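\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[thm]
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\kb}{\bar k}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\title{On Deciding Whether a Linear Differential Equation\\
Can Be Solved by Hypergeometric Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
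\maketitle

\begin{abstract}
It is shown to be decidable whether a linear differential equation of any
order, with coefficients in $\overline{\Q}(x)$, can be solved in finite terms
by generalized hypergeometric functions. The expressions allowed are very
general: algebraic operations, quadratures, composition, inversion and the
solution of implicit equations may be applied any number of times. Two facts
underlie the procedure. First, transcendental changes of variable never help.
The equation is solvable if and only if each simple factor of its Galois group
comes from a hypergeometric equation by an algebraic substitution. Second, the
degree of this substitution can be bounded in advance. For the Heun equation
the bound is an absolute constant. As an application, no such expression exists
for the Mathieu functions or the prolate spheroidal wave functions.
\end{abstract}

\section{Introduction}

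Let $L$ be a linear differential equation with rational coefficients. Whether
$L$ can be solved by quadratures depends only on its differential Galois group,
and is decided by the algorithms of Kovacic~\cite{Kov} and Singer~\cite{Si81}.
When it cannot, one turns to the classical special functions, most of which
derive from the generalized hypergeometric series ${}_pF_q$. Whether these
suffice is a harder question, because the Galois group does not answer it. As
far as we know, no decision procedure has been available, even in order two.

The simplest instance is the Heun equation. Maier~\cite{Ma} asked which of its
solutions can be written in terms of better known functions. He classified the
reductions to ${}_2F_1(R(x))$ with $R$ rational, and postponed those that
involve a prefactor or an algebraic~$R$. Reductions with a prefactor were later
tabulated by Vid\=unas and Filipuk~\cite{VF} and by van Hoeij and
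Vid\=unas~\cite{HV}. For other second-order equations there are effective
searches for hypergeometric solutions whose argument is rational, or algebraic
of small degree~\cite{BL,HY,IH}.

If such a search fails, the question remains open, for two reasons. The
argument of the hypergeometric function might be algebraic of higher degree.
Van Hoeij, van Straten and Zudilin~\cite{HSZ} identify the lack of a bound on
this degree as the main difficulty in excluding a solution. The argument might
also be transcendental, with hypergeometric functions, their integrals and
their inverses nested inside one another. The known impossibility results, due
to Krammer~\cite{Kr}, Bouw and M\"oller~\cite{BM}, and Fres\'an, Lam and
Qin~\cite{FLQ}, concern algebraic arguments and particular equations, whose
monodromy groups have suitable arithmetic invariants.

In this paper both difficulties are removed, for equations of every order and
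with singular points of every kind. Our main theorem (Theorem~\ref{thm:main})
gives a necessary and sufficient condition for a solution of $L$ to have a
hypergeometric closed form, in the wide sense of Definition~\ref{def:closed},
and an algorithm that tests the condition. Its consequence for the Heun
equation is Theorem~\ref{thm:heun}. In \S\ref{sec:gen} the criterion is
extended to other families of basic functions. In \S\ref{sec:mathieu} we apply
it to the Mathieu and spheroidal equations.

The elimination of transcendental arguments uses differential forms in the
manner of Ax~\cite{Ax}. Its second half is a case of the Ax--Schanuel theorem
of Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite{BCFN}, which we prove
directly. Implicitly defined \emph{elementary} functions were treated by
Risch~\cite{Ri} and by Jaoui and Kirby~\cite{JK}. The degree bound is modelled
on the theory of cores of correspondences between hyperbolic
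curves~\cite{Mo}, which rests on Margulis's commensurator theorem and was
applied to uniformizing equations in~\cite{CFN}. Here the equations need not be
uniformizing, or even Fuchsian, and a different proof is needed.

No claim is made that the algorithm is practical. It contains an absolute
constant, determined by the finite list of arithmetic triangle groups, that we
have not computed.

\section{Preliminaries}

\subsection{The Equations}\label{sec:eq}

The Heun equation is
\begin{equation}\label{eq:heun}
y''+\Bigl(\frac\gamma x+\frac\delta{x-1}+\frac\epsilon{x-d}\Bigr)y'
+\frac{\alpha\beta x-q}{x(x-1)(x-d)}\,y=0,\qquad
\alpha+\beta+1=\gamma+\delta+\epsilon .
\end{equation}
A \emph{hypergeometric equation} of order $n\ge1$ is one of the form
\begin{equation}\label{eq:hyp}
\Bigl[\,\prod_{i=1}^n(\vartheta-a_i)-z\prod_{j=1}^m(\vartheta-b_j)\Bigr]F=0,
\qquad \vartheta=z\frac d{dz},\quad 0\le m\le n,
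\end{equation}
with $a_i,b_j\in\C$. Up to $z\mapsto\pm z^{\pm1}$ and a power of $z$ as
prefactor, these are the equations of the functions ${}_pF_q$. The case $n=m=2$
is Gauss's equation. We use the following facts, for which
see~\cite[Chapter~3]{Ka} and~\cite{BH}.

\begin{enumerate}
\item[(H1)] The equation is irreducible iff no $a_i-b_j$ is an integer. Its
isomorphism class then depends only on the parameters modulo~$\Z$. In general,
its composition factors are hypergeometric or of order one.
\item[(H2)] Suppose it is irreducible. It may be Kummer induced, in which case
a substitution $z=w^e$ turns it into a direct sum of rescaled hypergeometric
equations of lower order. If it is not, the derived group of the identity
component of its Galois group is trivial, $SL_n$, $SO_n$ or $Sp_n$, or else
$m<n\le9$ and this group has at most three simple factors
\cite[Theorems 3.5.8 and 3.6]{Ka}.
\item[(H3)] If $m<n$, the only singular points are $0$, which is regular, and
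$\infty$, where the slopes are at most~$1$. If $m=n$, the equation is Fuchsian
with singular points $0,1,\infty$. If it is also irreducible, its local
monodromy at $1$ is a pseudo-reflection, and its monodromy group is defined
over the ring $\Z[e^{\pm2\pi ia_i},e^{\pm2\pi ib_j}]$.
\end{enumerate}

\subsection{Closed Forms}

\begin{defn}\label{def:closed}
Let $\HH$ be the smallest class of germs of holomorphic functions of one
variable with the following properties.
\begin{enumerate}
\item[(i)] It contains the constants, and every solution of every equation
\eqref{eq:hyp} at an ordinary point.
\item[(ii)] With $f$, it contains $f'$ and the primitives of $f$.
\item[(iii)] Let $u_1,\dots,u_l$ be germs at $x_0$, and let $f_j\in\HH$ be a
germ at $u_j(x_0)$. Suppose that
\[
P_i\bigl(x,u_1,\dots,u_l,f_1(u_1),\dots,f_l(u_l)\bigr)=0,\qquad i=1,\dots,l,
\]
where the $P_i$ are polynomials, and that the Jacobian determinant of this
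system with respect to $u_1,\dots,u_l$ is not identically zero along the
solution. Then each $u_j$ is in $\HH$.
\end{enumerate}
A function \emph{has a closed form} if one of its germs is in $\HH$.
\end{defn}

Rule (iii) includes the field operations, the solution of algebraic equations,
composition and inversion. So all Liouvillian functions have closed forms. So
do the Bessel and Airy functions, the elliptic and modular functions, the
Lambert function, and everything built from them by the same rules.

\subsection{Simple Factors}\label{sec:simple}

Let $\kb$ be an algebraic closure of $\C(x)$. We regard a differential equation
as a vector space with a connection, and use standard differential Galois
theory~\cite{PS}. Over $\kb$, the Galois group of an equation $L$ is connected.
Dividing it by its radical and then by the centre leaves a product of simple
adjoint groups. Let $G$ be one of these, with Lie algebra $\g$. The connection
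$M$ over $\kb$ that corresponds to the representation $\g$ is called a
\emph{simple factor} of $L$.

The connection $M$ is irreducible and carries a horizontal Lie bracket. By
Schur's lemma, an isomorphism between simple factors has exactly one constant
multiple that preserves brackets. Together with its bracket, $M$ is defined
over the function field of a compact Riemann surface $X$ that covers the
$x$-line. For a suitable $X$ it is the adjoint of a system
\begin{equation}\label{eq:reduced}
Y'=AY,\qquad A\in\g\otimes\C(X),
\end{equation}
that has a $G$-valued solution $Y$ with entries in the Picard--Vessiot field of
$L$ \cite[\S1.5]{PS}. The field $\C(X)(Y)$ has transcendence degree $1+\dim G$
over $\C$. The Picard--Vessiot field of $L$ is reached from the fields
$\C(X)(Y)$ of all the simple factors by adjoining algebraic elements,
primitives, and exponentials of primitives.

We call $M$ an \emph{algebraic pullback} of $M_0$ if $M\cong u^*M_0$ for some
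nonconstant $u\in\kb$. Given a curve $X$ on which $M$ is defined, let $g$ be its
genus, $s$ the number of singular points of $M$ on it, and $\iota$ the
irregularity of $M$, i.e., the sum of all the slopes at all points. The number
$\iota$ is an integer, and is multiplied by the degree under pullback. Put
\begin{equation}\label{eq:bounds}
N(M)=\max(9,\dim G),\qquad
B(M)=C\,2^{2g+s}\bigl(N(M)^2+\iota+g+s\bigr),
\end{equation}
where $C$ is a sufficiently large absolute constant.

\begin{lem}\label{lem:standard}
Every simple factor of a hypergeometric equation is an algebraic pullback of a
simple factor $M_0\subset\End H$, where $H$ is an irreducible hypergeometric
equation of order $n\le N(M_0)$, and one of the following holds.
\begin{enumerate}
\item[\rm(a)] $m<n$, and $M_0$ is defined on the line $X_0$ with coordinate
$z^{1/e}$, for some $e\le3$. It is regular singular at $0$, irregular at
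$\infty$, has no other singular point, and has irregularity at most $3n^2$.
\item[\rm(b)] $m=n$, the connection $M_0$ is the only simple factor of $H$, and
it is defined on the $z$-line $X_0$. If $G=PGL_2$, then $n=2$.
\end{enumerate}
\end{lem}

Such an $M_0$ will be called \emph{standard}.

\begin{proof}
By (H1), (H2) and induction on the order, we may take $H$ irreducible and not
Kummer induced. Its Galois group is reductive, so $M_0\subset\End H$, and (H2)
bounds $n$.

Let $m<n$. The stabilizer of the given factor in the Galois group has index at
most~$3$. It defines a covering unramified outside $0,\infty$, which is $X_0$.
If $M_0$ were Fuchsian its monodromy would be cyclic, so it is irregular at
$\infty$. The bound on the irregularity follows from (H3).

Let $m=n$. There is only one simple factor unless the group in (H2) is $SO_4$.
In that case the local monodromy at $1$ is a pseudo-reflection normalizing
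$SO_4$. It is therefore an orthogonal reflection, and it exchanges the two
factors. So $M_0$ is defined on a double cover branched at $1$ and at exactly
one of $0,\infty$. This cover has genus zero and $M_0$ is not singular over
$1$, so $M_0$ has three singular points. Finally, a $PGL_2$-local system with
Zariski dense monodromy on a thrice-punctured sphere comes from Gauss's
equation. This disposes of $SO_4$ and proves the last assertion.
\end{proof}

\subsection{Canonical Valuations}\label{sec:val}

Fix a $\Q$-linear map $r:\C\to\R$ with $r(1)=1$. Consider a connection on a
curve, and a point with local parameter $t$. By the Levelt--Turrittin theorem,
over a finite extension of $\C((t))$ there is a basis $(e_i)$ in which the
connection matrix is $dQ+\Lambda\,dt/t$. Here $Q$ is diagonal and polynomial in
a root of $1/t$, and $\Lambda$ is a constant Jordan matrix commuting with $Q$.
Set
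\[
v\Bigl(\sum f_ie_i\Bigr)=\min_i\bigl(\ord_tf_i+r(\Lambda_{ii})\bigr).
\]
The entries of a horizontal map between two such normal forms are constant
multiples of powers $t^{\lambda-\lambda'}$ with $\lambda-\lambda'\in\Q$, where
$\lambda,\lambda'$ are the corresponding exponents. So $v$ is independent of
the basis, and horizontal maps never decrease it. It is compatible with duals
and tensor products, and under pullback it is multiplied by the ramification
index. This is the construction behind the canonical lattices of Deligne and
Malgrange~\cite{Mal}.

\subsection{Automorphisms}\label{sec:auto}

For a simple factor $M$, let
\[
\GG=\{\sigma\in\Aut(\kb/\C):\ \sigma^*M\cong M\}.
\]
This is the group of algebraic changes of variable that leave $M$ unchanged.
Since bracket-preserving isomorphisms are unique, $\GG$ acts semilinearly on
$M$. If $M$ is defined on $X$, then $\GG\supset\mathrm{Gal}(\kb/\C(X))$, so the
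fixed field of $\GG$ lies in $\C(X)$.

Suppose that this fixed field is not $\C$. It is then the function field of a
curve $X_*$, which we call the \emph{core} of $M$. In this case
$\GG=\mathrm{Gal}(\kb/\C(X_*))$, and $M$ descends to $X_*$. Every curve on
which $M$ is defined maps to $X_*$, and $M$ is the pullback under this map.

If $M$ is Fuchsian and $\tau\in\Aut(\C)$, applying $\tau$ to the monodromy
matrices gives a \emph{conjugate} $M^\tau$. By the Riemann--Hilbert
correspondence, conjugation commutes with pullback and does not change $\GG$.

\section{Solvability by Hypergeometric Functions}

We can now state the main theorem.

\begin{thm}\label{thm:main}
Let $y\ne0$ be an analytic function that satisfies a linear differential
equation over $\C(x)$, and let $L$ be the equation of least order that it
satisfies. The following are equivalent.
\begin{enumerate}
\item[\rm(1)] $y$ has a closed form.
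\item[\rm(2)] Every solution of $L$ has a closed form.
\item[\rm(3)] Every simple factor of $L$ is an algebraic pullback of a simple
factor of a hypergeometric equation.
\item[\rm(4)] For every simple factor $M$ of $L$, defined on a curve $X$, there
exist an irreducible hypergeometric equation $H$ of order at most $N(M)$, a
curve $Z$ with nonconstant maps $p:Z\to X$ and $u:Z\to\PP$ of degree at most
$B(M)$, and a nonzero horizontal map $p^*M\to u^*\End H$ defined over $\C(Z)$.
\end{enumerate}
Moreover, there is an algorithm that decides whether these conditions hold,
given a linear equation for $y$ over $\overline\Q(x)$ and algebraic initial
values at an algebraic ordinary point.
\end{thm}

\begin{rem}
Applied to a basis of solutions, the algorithm decides whether a given equation
can be solved completely in closed form. When the answer is yes, it finds the
equations $H$ and the substitutions $u$.
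\end{rem}

\begin{rem}
The theorem says that a closed form, if there is one, can be taken to be of a
simple kind. Hypergeometric functions of algebraic arguments are adjoined
first, and only Liouvillian operations are used afterwards.
\end{rem}

\begin{rem}
The examples of \cite{Kr,BM,FLQ} are not algebraic pullbacks of Gauss's
equation. By the theorem and Lemma~\ref{lem:standard}, their solutions have no
closed form at all.
\end{rem}

The proof has three parts. We first show that (1) implies (3), then that (3)
implies (4), and finally that (4) can be tested.

\subsection{Transcendental Substitutions}

In this subsection, a \emph{field} is a finitely generated field $K\supset\C(x)$
of meromorphic germs at some point, stable under $D=d/dx$. Its constants are
$\C$. Let $\Omega_K$ be its space of K\"ahler differentials over $\C$, and let
$I_K\subset\Omega_K$ be the hyperplane of forms that vanish on $D$. This
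hyperplane does not depend on which nonconstant element of $K$ serves as the
independent variable. That is why it is suited to composition and inversion.

Suppose that a simple factor of some equation is written as in
\eqref{eq:reduced}, with solution $Y$. Suppose that $u\in K$ is nonconstant,
and that $A(u)$ and $Y(u)$ have entries in $K$. Writing $A,Y$ for these
matrices, put
\begin{equation}\label{eq:theta}
\Theta=Y^{-1}dY-Y^{-1}AY\,du\ \in\ \g\otimes I_K .
\end{equation}
A direct computation gives
\begin{equation}\label{eq:MC}
d\Theta=-\Theta\wedge\Theta .
\end{equation}
The components of $\Theta$ are linearly independent over $K$. Indeed, together
with $du$ they span the differentials of the subfield $\C(u,A,Y)$, which has
transcendence degree $1+\dim G$. If the equation is hypergeometric, we call
$\Theta$ a \emph{hypergeometric form}.

\begin{defn}
A field $K$ is \emph{admissible} if there are subspaces
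$J_0\subset J_1\subset\dots\subset J_h=I_K$ such that
\begin{enumerate}
\item[(i)] $J_0$ is spanned by the components of finitely many hypergeometric
forms;
\item[(ii)] $J_j=J_{j-1}+K\eta_j$, where $d\eta_j$ lies in the exterior ideal
generated by $J_{j-1}$.
\end{enumerate}
\end{defn}

By \eqref{eq:MC}, each $dJ_j$ lies in the ideal generated by $J_j$. Notice that
if $I_K$ is spanned by the images of finitely many spaces $I_{K_i}$ with $K_i$
admissible, then $K$ is admissible. One takes all the hypergeometric forms
first, and then concatenates the lists of forms $\eta_j$. In particular, a
compositum of admissible fields is admissible.

\begin{prop}\label{prop:adm}
Every germ in $\HH$ lies in an admissible field.
\end{prop}

\begin{proof}
An algebraic extension $K'$ of an admissible field $K$ is admissible, because
$I_{K'}=K'\otimes I_K$. Suppose $f'=w$ or $f'/f=w$, with $w\in K$. Then
$I_{K(f)}$ is spanned by $I_K$ and the form $\eta=df-w\,dx$ or
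$\eta=df/f-w\,dx$. In either case $d\eta=-(dw-w'dx)\wedge dx$ lies in the ideal
generated by $I_K$. So $K(f)$ is admissible. This deals with rule (ii) of
Definition~\ref{def:closed}.

For rule (i), consider the field generated by the fields $\C(X)(Y)$ of the
simple factors of \eqref{eq:hyp}. It is admissible with $h=0$. By
\S\ref{sec:simple}, the Picard--Vessiot field is obtained from it by extensions
of the kinds just treated.

For rule (iii), let $f_j$ lie in an admissible field $K_j$. When $u_j$ is
nonconstant, composition with $u_j$ embeds $K_j$ in the germs at $x_0$. Let $K$
be generated by $x$ and the images of these embeddings. Differentiating the
system shows that $u_j'\in K$, so $K$ is stable under $D$. Let $J\subset I_K$
be spanned by the images of the $I_{K_j}$. Modulo $J$, the space $\Omega_K$ is
spanned by $dx$ and the $du_j$, and $d(f_j(u_j))\equiv f_j'(u_j)\,du_j$. This
congruence is trivially true if $u_j$ is constant. Now the relations $dP_i=0$
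and the Jacobian condition show that each $du_j$ is a multiple of $dx$ modulo
$J$. Hence $J=I_K$, and $K$ is admissible.
\end{proof}

\begin{lem}\label{lem:all}
If $y$ lies in an admissible field, then at a suitable point the
Picard--Vessiot field of its minimal equation $L$ lies in an admissible field.
\end{lem}

\begin{proof}
Write the given field as $\C(V)$, with $V$ a smooth affine variety. After
shrinking $V$, we may assume that $D$, $y$ and all the data in the definition
of admissibility are regular on $V$. We may also assume that the $Du$ of each
hypergeometric form vanishes nowhere, and that the given forms span the
annihilator of $D$ at every point.

The integral curve of $D$ through any point of $V$ defines a field of germs,
namely the function field of its Zariski closure. Restricting the data shows
that this field is admissible. On the curve, $y$ restricts to a solution of $L$.

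Let $n$ be the order of $L$. By minimality, $y,y',\dots,y^{(n-1)}$ are linearly
independent over $\C(x)$. So their restrictions to a general fibre $x=x_1$ of
$V$ are linearly independent over $\C$. The solutions obtained from $n$
suitable points of this fibre therefore form a basis. Take the compositum of
the $n$ corresponding fields.
\end{proof}

\begin{prop}\label{prop:liouville}
If the Picard--Vessiot field of $L$ lies in an admissible field $K$, then every
simple factor of $L$ is an algebraic pullback of a simple factor of a
hypergeometric equation.
\end{prop}

\begin{proof}
Let $\Theta$ be the form \eqref{eq:theta} of a simple factor of $L$, with
$u=x$. On $I_K$ the Lie derivative along $D$ is $\omega\mapsto i_Dd\omega$. It
annihilates the components of $\Theta$ and of the hypergeometric forms, by
\eqref{eq:MC}. It preserves each $J_j$, and maps $\eta_j$ into $J_{j-1}$. We use
the usual fact that in a differential module over $K$, the linear relations
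among horizontal vectors are spanned by those with constant coefficients.

\emph{Step 1. The components of $\Theta$ are dependent modulo $J_0$.} They
vanish modulo $J_h$. So if the claim is false, there is a $j$ such that they
are independent modulo $J_{j-1}$ and dependent modulo $J_j$. These components
and $\eta_j$ are horizontal in $I_K/J_{j-1}$. Hence
\[
\ell(\Theta)\equiv c\,\eta_j \pmod{J_{j-1}}
\]
for some nonzero $\ell\in\g^*$ and some $c\in\C$. Applying $d$, we find that
$\ell(\Theta\wedge\Theta)$ vanishes in $\bigwedge^2(\Omega_K/J_{j-1})$. Since
the components of $\Theta$ are independent modulo $J_{j-1}$, this means that
$\ell$ vanishes on $[\g,\g]=\g$, a contradiction.

\emph{Step 2. $\Theta$ is a hypergeometric form, up to an isomorphism of Lie
algebras.} Let $\Theta_1,\dots,\Theta_l$ be the hypergeometric forms defining
$J_0$, with values in $\g_1,\dots,\g_l$. Let
$\mathfrak h\subset\g\oplus\g_1\oplus\dots\oplus\g_l$ be the smallest complex
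subspace in which $(\Theta,\Theta_1,\dots,\Theta_l)$ takes its values. The
components of this form in a basis of $\mathfrak h$ are independent over $\C$,
and hence over $K$. So \eqref{eq:MC} shows that $\mathfrak h$ is a subalgebra.
It projects onto each summand, because each single form has independent
components. Thus $\mathfrak h$ is semisimple, and each projection maps one of
its simple ideals isomorphically and kills the others.

By Step~1, $\mathfrak h$ does not contain the summand $\g$. So the ideal that
maps onto $\g$ also maps onto some $\g_i$. After identifying $\g_i$ with $\g$,
and the adjoint groups accordingly, we have $\Theta=\Theta_i$.

\emph{Step 3.} Let $\Theta$ come from $(x,A,Y)$ and $\Theta_i$ from
$(u,A_i,Y_i)$, and put $T=YY_i^{-1}$. The equality $\Theta=\Theta_i$ becomes
\begin{equation}\label{eq:gauge}
dT=AT\,dx-TA_i\,du\qquad\text{in }\Omega_K .
\end{equation}
The entries of $T$ have differentials in the span of $dx$ and $du$, so they are
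algebraic over $\C(x,u)$. Suppose that $x$ and $u$ were algebraically
independent. Then $\partial T/\partial x=AT$, and giving $u$ a general constant
value would yield an algebraic fundamental solution of \eqref{eq:reduced}. This
is impossible. So $u$ and $T$ are algebraic over $\C(x)$, and \eqref{eq:gauge}
is the required isomorphism.
\end{proof}

\subsection{Algebraic Substitutions}

We next show that a standard factor has a core, apart from arithmetic
exceptions. The first two lemmas apply to any simple factor.

\begin{lem}\label{lem:canonical}
Let $M$ be a simple factor. Unless $M$ is Fuchsian with finite local
monodromies and unitary global monodromy, there is a subspace $S$ of $M$ or of
$\End M$ that is stable under $\GG$ and is not horizontal.
\end{lem}

\begin{proof}
In \S\ref{sec:val}, choose $r$ with values in $\Q$. On a sufficiently ramified
covering $Z$ of $X$, the normal forms need no further ramification and the
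valuations $v$ take integer values. The sections of $M$ with $v\ge0$ then form
a vector bundle $E$ on $Z$. Its formation commutes with further pullback. The
Killing form makes $E$ self-dual, so $\deg E=0$. Any construction on $E$ that
is canonical and commutes with finite pullback gives a $\GG$-stable object.

If $E$ is not semistable, let $S$ be its maximal destabilizing subbundle. If
$E$ is semistable but not polystable, let $S$ be its maximal polystable
subbundle of degree zero. Both commute with finite pullback
\cite[\S3.2]{HL}. Both are proper and nonzero, so they are not horizontal, as
$M$ is irreducible.

If $E$ is polystable, it has a unique flat unitary connection $\nabla_0$
\cite{NS}, and this too commutes with pullback. Let $\nabla$ be the connection
of $M$, and put $\Phi=\nabla-\nabla_0$. If $\Phi=0$, we are in the excluded
case. Otherwise let $S$ be the line in $\End M$ spanned by $\Phi/dx$. Both
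connections preserve the Killing form, so $\Phi$ has trace zero. But $G$ has no
nontrivial characters, so by Schur's lemma the only horizontal line in $\End M$
consists of the scalars.
\end{proof}

A \emph{projective structure} over $\kb$ is a local coordinate defined up to
M\"obius transformations, whose Schwarzian derivative lies in $\kb$. It is the
ratio of two solutions of a second-order equation. The difference of the
Schwarzians of two projective structures is a quadratic differential.

\begin{lem}\label{lem:jets}
Suppose that $S$ is as in Lemma~\ref{lem:canonical}, and that $M$ has no core.
Then $G=PGL_2$, and there is a $\GG$-invariant projective structure whose
equation has adjoint $M$.
\end{lem}

\begin{proof}
Write $M$ as in \eqref{eq:reduced}. Then $\varphi(x)=Y(x)^{-1}S(x)$ is a
nonconstant analytic curve in a Grassmannian, on which $\Aut\g$ acts. Let
$j_k(x)$ be the $k$-jet at $t=x$ of the unparametrized curve
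$t\mapsto Y(x)\varphi(t)$. By \eqref{eq:reduced}, it depends algebraically on
$x$. An element of $\GG$ changes $j_k$ only by the action of $(\Aut\g)(\kb)$.

Hence every invariant rational function on the Zariski closure of
$(\Aut\g)\cdot j_k(X)$ pulls back to an element of $\kb$ fixed by $\GG$. As
there is no core, all such functions are constant. By Rosenlicht's theorem on
rational quotients, the $k$-jets of $\varphi$ lie in a single orbit, with
finitely many exceptions on $X$.

Choose $x_0$ that is not exceptional for any $k$. The derivative of the $k$-jet
of $\varphi$ at $x_0$ is tangent to the orbit. So there is $\xi\in\g$ whose
vector field equals $\varphi'(x_0)$ at $\varphi(x_0)$, and whose normal
component along $\varphi$ vanishes to order $k$ there. As $k$ grows, these
$\xi$ form a decreasing sequence of nonempty affine spaces, which have a common
point. Thus the subalgebra $\mathfrak s\subset\g$ of vector fields tangent to
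$\varphi$ acts nontrivially on this curve.

For large $k$ and general $x$, the subspace $Y(x)\mathfrak s\subset\g$ is
defined by linear equations that depend algebraically on $j_k(x)$. So it is a
subspace of $M$ over $\kb$, and it is horizontal. Therefore $\mathfrak s=\g$. A
simple Lie algebra of vector fields on a curve is $\mathfrak{sl}_2$. So
$G=PGL_2=\Aut\g$, and $\varphi$ takes values in a one-dimensional orbit, which
is $\PP$. The stabilizer of $S$ is then a non-horizontal Borel subalgebra of
$M$, stable under $\GG$. The map $\varphi$, with values in $\PP$, is the
projective structure that it defines.
\end{proof}

\begin{prop}\label{prop:core}
A standard factor $M_0$ either has a core, or is an algebraic pullback of a
conjugate of the adjoint of the uniformizing equation of an arithmetic triangle
group. In particular, an irregular standard factor has a core.
\end{prop}

\begin{proof}
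Suppose there is no core.

We first arrange that Lemma~\ref{lem:canonical} applies. If it does not, we are
in case (b) of Lemma~\ref{lem:standard}, and the projective local monodromies
of $H$ have finite order. So the numbers $a_i-a_j$, $b_i-b_j$ and
$\sum a_i-\sum b_j$ are rational. After multiplying $F$ by a power of $z$, all
the parameters are rational. By (H3), the monodromy group is then defined over
a ring of cyclotomic integers. It is infinite, so some conjugate is not
unitary, and we replace $M_0$ by that conjugate.

By Lemma~\ref{lem:jets}, $G=PGL_2$ and there is a $\GG$-invariant projective
structure $P$ with adjoint $M_0$. Being invariant, it is defined on the line
$X_0$.

\emph{There is no other invariant projective structure.} If there were, the
difference would be a nonzero invariant quadratic differential $\psi$. The
coordinate $\zeta=\int\sqrt\psi$ defines an invariant projective structure. Its
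difference from $P$ is $c\psi$, where $c$ is invariant and hence constant. So
in the coordinate $\zeta$ the equation of $P$ has constant coefficients. This
contradicts $G=PGL_2$.

\emph{$P$ is Fuchsian with rational exponent differences.} Suppose not. Take
$r$ with values in $\Q$, and a $\Q$-linear map $w:\C\to\Q$ with $w(1)=0$. At an
ordinary or regular singular point $a$ with exponent difference $\theta$, put
$\rho_a=|r(\theta)|$ and $w_a=|w(\theta)|$. At an irregular point, put
$\rho_a=0$ and let $w_a$ be the slope. For a suitable $w$, not all the $w_a$
vanish. So there is $\lambda\in\Q$ with
\[
\sum_{a\in X_0}(\rho_a+\lambda w_a-1)=-2 .
\]
As $X_0$ has genus zero, there is an algebraic $1$-form $\omega$, a power of
which is rational on $X_0$, with order $\rho_a+\lambda w_a-1$ at each point
$a$.

Under pullback, $\rho_a$, $w_a$ and $1+\ord_a\omega$ are all multiplied by the
ramification index. So on any covering, the divisor of $\omega$ is determined
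by $P$. It follows that for $\sigma\in\GG$ the ratio $\sigma\omega/\omega$ has
no zeros or poles, and is constant. Therefore $\int\omega$ defines an invariant
projective structure. Its equation is solvable by quadratures, so it differs
from $P$. This contradicts the preceding paragraph.

Thus $H$ is Gauss's equation, and its parameters may be taken to be rational.
Let $\Gamma$ be its projective monodromy group, which is not unitary. By the
classical theory, $\Gamma\subset PSL_2(\R)$ is generated by the rotations about
the vertices of a hyperbolic triangle through twice its angles, ideal vertices
being allowed.

Lemmas \ref{lem:canonical} and \ref{lem:jets} apply to each non-unitary
conjugate of $M_0$, and by uniqueness they always produce the same $P$. So all
the non-unitary conjugates have the same character. In other words, the totally
real field generated by the adjoint traces of $\Gamma$ has exactly one
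embedding at which $\Gamma$ is not unitary. These traces are algebraic
integers. Hence the subgroup generated by squares in $\Gamma$ lies in the norm
one group of an order in a quaternion algebra that is split at exactly one real
place \cite[Chapters 3 and 8]{MR}. In particular, $\Gamma$ is discrete.

The Schwarz map of the triangle induces a branched local isometry from the
doubled triangle to $\Gamma\backslash\mathbb H$. The doubled triangle is
complete and has finite area, so the map is onto and $\Gamma$ is an arithmetic
lattice. Moreover, $M_0$ is the pullback under this map of the adjoint local
system of $\Gamma\backslash\mathbb H$. A deformation of the lattice $\Gamma$
would deform the monodromy of $H$ without changing its local conjugacy classes,
and Gauss's equation is rigid. So $\Gamma$ is a triangle group.
\end{proof}

\begin{prop}\label{prop:degree}
If a simple factor $M$ is an algebraic pullback of a simple factor of a
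hypergeometric equation, then it satisfies condition {\rm(4)} of
Theorem~\ref{thm:main}, with $H$ as in Lemma~\ref{lem:standard}.
\end{prop}

\begin{proof}
We may assume that $M\cong u^*M_0$ with $M_0$ standard. Identifying
$\overline{\C(u)}$ with $\kb$, we regard $M$ as a single connection that is
defined both on $X$ and on $X_0$.

Suppose first that $M$ has a core $X_*$. If $M$ is irregular, its irregularity
on $X_*$ is at least $1$. Hence
\begin{equation}\label{eq:irr}
\deg(X\to X_*)\le\iota,\qquad \deg(X_0\to X_*)\le3N(M)^2 .
\end{equation}
If $M$ is Fuchsian, give each point of $X_*$ the order of the local monodromy
there, which may be infinite. The resulting orbifold is hyperbolic, since the
monodromy group is not virtually abelian. So its Euler characteristic is at
most $-1/42$. At a point of $X$ where $M$ is not singular, the ramification
index is a multiple of the order assigned to its image. The Riemann--Hurwitz
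formula therefore gives
\begin{equation}\label{eq:RH}
\deg(X\to X_*)\le42(2g-2+s),\qquad \deg(X_0\to X_*)\le42 .
\end{equation}
In both cases, let $Z$ be the curve with function field $\C(X)\C(X_0)$. Then
$\deg p\le\deg(X_0\to X_*)$ and $\deg u\le3\deg(X\to X_*)$. The two models of
$M$ agree on $Z$, and the inclusion $M_0\subset\End H$ is defined on $X_0$. So
(4) holds.

Now suppose there is no core. By Proposition~\ref{prop:core}, some conjugate
$M^\tau$ is an algebraic pullback of the adjoint local system of an arithmetic
triangle group $\Delta$. The monodromy group of $M^\tau$ on $X$ is then
commensurable with $\Delta$. Let $X'\to X$ be the covering, unramified outside
the singular points, that corresponds to the subgroup of the fundamental group
generated by squares. Its degree is at most $2^{2g+s}$. On $X'$ the monodromy
lies in the norm one group $\mathcal O^1$ of a maximal order in the quaternion
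algebra of $\Delta$ \cite[Chapter 8]{MR}.

On some finite covering of $X'$, the Schwarz map of $\Delta$ gives a
holomorphic map from the universal cover to $\mathbb H$ that is equivariant for
the monodromy. Such a map is unique, because an irreducible local system
underlies at most one polarizable variation of Hodge structure, up to a shift
\cite[\S1.13]{De}. So it descends to $X'$. We obtain a nonconstant algebraic
map from $X'$ to the Shimura curve $\mathcal O^1\backslash\mathbb H$, under
which the adjoint local system pulls back to $M^\tau$. As in \eqref{eq:RH}, its
degree is at most $42\cdot2^{2g+s}(2g-2+s)$.

There are only finitely many arithmetic triangle groups~\cite{Ta}. Each of
their quaternion algebras has finitely many maximal orders, up to conjugation
by elements of positive norm. For each pair $(\Delta,\mathcal O)$, fix once and
for all a common finite covering of $\Delta\backslash\mathbb H$ and
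$\mathcal O^1\backslash\mathbb H$. Let $Z$ be a component of its fibre product
with $X'$. If $C$ in \eqref{eq:bounds} is large enough, both projections of $Z$
have degree at most $B(M)$. On $Z$, the connection $M^\tau$ is the pullback of
the adjoint of the uniformizing equation of $\Delta$. A conjugate of a Gauss
equation is again a Gauss equation, so applying $\tau^{-1}$ gives~(4).
\end{proof}

\subsection{The Decision Procedure}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
Trivially (2) implies (1). Proposition~\ref{prop:adm}, Lemma~\ref{lem:all} and
Proposition~\ref{prop:liouville} show that (1) implies (3), and
Proposition~\ref{prop:degree} shows that (3) implies (4).

Suppose that each simple factor $M$ has a nonzero horizontal map to some
$u^*\End H$, with $u$ algebraic and $H$ hypergeometric. The map is injective,
since $M$ is irreducible. So the solutions of $M$ lie in the field generated by
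algebraic functions and the solutions of $H$ evaluated at $u$. By
\S\ref{sec:simple}, the solutions of $L$ are reached from these fields by
Liouvillian operations. Their germs at a general point are therefore in $\HH$.
Thus (4) implies (2). Notice that this argument uses neither the irreducibility
of $H$ nor any of the bounds.

It remains to show that the conditions can be tested.

\emph{Step 1. The simple factors can be computed.} The minimal equation $L$ is
computable~\cite{BRS}. So is its Galois group, as a group of linear maps of the
space $V$ of power series solutions~\cite{Hr,Fe}. From it we obtain the radical
$\mathfrak r$ of its Lie algebra, and the ideals
$\mathfrak a\supset\mathfrak r$ for which $\mathfrak a/\mathfrak r$ is simple.
These subspaces of $\End V$ are stable under the identity component. So they
are the fibres, at the base point, of horizontal subspaces of $\End L$ with
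coefficients algebraic over $\overline\Q(x)$. An exhaustive search will find
these subspaces. Their quotients are the simple factors $M$, each given by an
explicit matrix on an explicit curve $X$. We can then compute $N(M)$ and an
upper bound for $B(M)$.

\emph{Step 2. The horizontal map in {\rm(4)} has bounded degree.} Use the
valuations of \S\ref{sec:val}, with $r=\operatorname{Re}$. For a connection
with a chosen basis, let $\delta_a\ge0$ be the least number such that
$v\ge-\delta_a$ at the point $a$, on both the basis and the dual basis. Put
$\delta=\sum_a\delta_a$. An upper bound for $\delta(M)$ can be computed from
the formal solutions of $M$.

By (H1), the parameters of $H$ may be taken to have real parts in $[0,1]$. Use
the basis $F,\vartheta F,\dots,\vartheta^{n-1}F$. Then $\delta_a=0$ outside
$0,1,\infty$. At these three points the slopes are at most $1$, and the
exponents of the formal solutions are explicit affine functions of the
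parameters. This bounds $v$ from below on the basis. The Wronskian satisfies an
explicit first-order equation, which bounds $v$ from above on the determinant
of the basis. Cramer's rule then bounds $v$ from below on the dual basis. So
$\delta(\End H)\le2\delta(H)\le c(n)$, for a computable function $c$.

Horizontal maps do not decrease $v$. Hence each entry of the matrix $T$ of the
map in (4) has at most
\[
\delta(M)\deg p+c(n)\deg u
\]
poles on $Z$, counted with multiplicity.

\emph{Step 3. Elimination.} Choose affine coordinates on $X$, and consider the
affine space with these coordinates, the coordinate $u$, and the entries of
$T$. By Step~2, if (4) holds then the image of $Z$ in this space has degree at
most a computable number $B'$. For each $m\le n\le N(M)$, consider the
following statement.
\begin{quote}
There are parameters $a_i,b_j$ and an irreducible curve of degree at most $B'$
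lying over $X$, on which $x$ and $u$ are nonconstant and $T$ is not identically
zero, and along which $dT=A_H(u)\,T\,du-TA_M\,dx$.
\end{quote}
Here $A_H$ and $A_M$ are the matrices of the systems $\End H$ and $M$. Curves
of bounded degree form an effectively constructible family, by means of their
Chow forms. So this is a first-order sentence about algebraically closed
fields, with coefficients in $\overline\Q$, and elimination of quantifiers
decides it.

If (4) holds, then for each $M$ one of these finitely many sentences is true.
Conversely, if for each $M$ one of them is true, then (2) holds, by the second
paragraph of this proof.
\end{proof}

For the Heun equation, the theorem takes the following form. It shows that once
the equation is not solvable by quadratures, nothing is gained by going beyond
Gauss's function and algebraic arguments of bounded degree.

\begin{thm}\label{thm:heun}
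There is an absolute constant $B_0$ with the following property. Suppose that a
nonzero solution $y$ of a Heun equation \eqref{eq:heun} has a closed form. Then
either the equation is solvable by quadratures, or
\[
y=w\,\bigl(r_0F(u)+r_1F'(u)\bigr).
\]
Here $F$ is a solution of Gauss's equation, $r_0$ and $r_1$ are algebraic
functions, $w$ is a product of complex powers of algebraic functions, and $u$
satisfies a nonzero polynomial equation $P(x,u)=0$ of degree at most $B_0$ in
each variable.
\end{thm}

\begin{proof}
If the equation is not solvable by quadratures, its Galois group contains
$SL_2$. It is then the minimal equation of $y$. It has one simple factor $M$,
which is defined on the $x$-line, with $g=0$, $s\le4$ and $\iota=0$. As $M$ is
Fuchsian and $G=PGL_2$, the equation $H$ given by
Proposition~\ref{prop:degree} is Gauss's. Two second-order equations with the
same simple factor become isomorphic over $\kb$ after one of them is multiplied
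by a square root of the ratio of their Wronskians. This square root is $w$.
\end{proof}

\section{A Generalization}\label{sec:gen}

Let $\mathcal E$ be any family of linear differential equations over $\C(z)$
that includes $F'=F$. Define $\HH(\mathcal E)$ as in
Definition~\ref{def:closed}, using the members of $\mathcal E$ in place of the
hypergeometric equations.

\begin{thm}\label{thm:gen}
Let $y\neq0$ have minimal equation $L$ over $\C(x)$. Some germ of $y$ lies in
$\HH(\mathcal E)$ if and only if every simple factor of $L$ is an algebraic
pullback of a simple factor of a member of $\mathcal E$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:adm}, Lemma~\ref{lem:all} and
Proposition~\ref{prop:liouville} use no property of the equations
\eqref{eq:hyp}. They prove the `only if' half. The `if' half follows from
\S\ref{sec:simple}, as in the proof of Theorem~\ref{thm:main}.
\end{proof}

For example, let $\mathcal E$ consist of all equations of order at most two.
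These include the Heun equation and its confluent forms, and their simple
factors have $G=PGL_2$. So a solution of an equation with Galois group $SL_n$,
$n\ge3$, cannot be built from them unless it is zero. Singer~\cite{Si85} proved
this for towers of second-order linear equations. Theorem~\ref{thm:gen} shows
that inverse and implicit functions do not help either. We do not claim a
decision procedure for a general family $\mathcal E$.

\section{The Mathieu and Spheroidal Equations}\label{sec:mathieu}

In particular cases, the core can be used directly, and no computation is
needed. We illustrate this with a confluent form of the Heun equation.

\begin{thm}\label{thm:confluent}
Let $L$ be a second-order equation over $\C(t)$ whose singular points are
$0,1,\infty$. Suppose that $0$ and $1$ are regular singular with nontrivial
projective local monodromy, and that at $\infty$ the ratio of two formal
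solutions has exponential part $\exp(c\sqrt t)$, with $c\ne0$. If $L$ is not
solvable by quadratures, then no nonzero solution has a closed form.
\end{thm}

\begin{proof}
The simple factor $M$ of $L$ has slopes $\frac12,\frac12,0$ at $\infty$, so
$\iota=1$. Suppose that a nonzero solution has a closed form. By
Theorem~\ref{thm:main}, $M$ is an algebraic pullback of a standard factor,
which must be of type (a) in Lemma~\ref{lem:standard}. By
Proposition~\ref{prop:core}, there is a core. By \eqref{eq:irr}, the core is
the $t$-line itself.

So there is a map $t=R(v)$ from the line $X_0$ under which $M$ pulls back to
$M_0$. Each pole of $R$ is an irregular point of $M_0$, so $R$ is a polynomial,
of degree $d$ say. Since $M_0$ has no finite singular point other than $v=0$,
every zero of $R(R-1)$ other than $v=0$ is multiple. The number of distinct
zeros is therefore at most $1+(2d-1)/2<d+1$. But $R'$ has degree $d-1$, so
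$R(R-1)$ has at least $2d-(d-1)=d+1$ distinct zeros. This is a contradiction.
\end{proof}

\begin{cor}
Let $a,\lambda\in\C$, and let $q,c\ne0$. No nonzero solution of the Mathieu
equation
\[
y''+(a-2q\cos2x)\,y=0,
\]
or of the prolate spheroidal equation
\[
\bigl((1-x^2)y'\bigr)'+(\lambda-c^2x^2)\,y=0,
\]
has a closed form.
\end{cor}

\begin{proof}
The substitutions $t=\cos^2x$ and $t=x^2$, respectively, preserve the property
of having a closed form. They lead to equations of the type in
Theorem~\ref{thm:confluent}. In the Mathieu case, the exponents at both $0$ and
$1$ are $0,\frac12$. In the spheroidal case they are $0,\frac12$ at $t=0$, and
$t=1$ is a logarithmic singular point.

It remains to exclude solvability by quadratures. The local Galois group at
$\infty$ is irreducible and contains a torus that is not central. So if the
equation were solvable by quadratures, its Galois group would permute the two
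lines spanned by the formal solutions $y_1,y_2$ at $\infty$. A logarithmic
singular point makes this impossible in the spheroidal case. In the Mathieu
case, $(y_1y_2)^2$ would be a rational function, because the square of the
Wronskian is rational. It would have no finite pole, since the exponents are
nonnegative. But $y_1$ and $y_2$ behave like $t^{-1/4}\exp(\pm2\sqrt{-qt})$, so
it would vanish at $\infty$, and hence vanish identically. This is absurd.
\end{proof}

\end{document}
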